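\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\def\bR{\mathbb{R}}
\def\cB{\mathcal{B}}
\def\cI{\mathcal{I}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cZ{\mathcal{Z}}
\def\cF{\mathscr{F}}
\def\tM{\tilde M}
\def\st{{\rm s}}
\def\un{{\rm u}}
\def\sst{{\rm ss}}
\def\uun{{\rm uu}}

\newtheorem{thmy}{Theorem}
\renewcommand{\thethmy}{\Alph{thmy}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Expansive models without conjugate points]{Expansive models for geodesic flows of three-manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $3$-manifold without conjugate points and with Gromov hyperbolic fundamental group. We prove that geodesic rays diverge in its universal covering. We deduce that the geodesic flow is time-preserving semi-conjugate to an expansive flow with local product structure on a manifold homeomorphic to $T_1M$. The semi-conjugacy preserves the entropy of every invariant measure. This follows from a second result: the geodesic flow of any closed manifold without conjugate points is entropy-expansive. We obtain new cases of uniqueness of the measure of maximal entropy.
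\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since Morse \cite{Mor} it has been known that a metric without conjugate points on a closed surface of higher genus has, up to a bounded error, the same geodesics as a hyperbolic metric. Ghys \cite{Ghy} turned this into a map between the two geodesic flows which sends orbits to orbits, at the price of a change of time. To transfer entropy and invariant measures one wants a model which keeps the time.

Given continuous flows $\phi_t$ on $Y$ and $\psi_t$ on $X$, a \emph{time-preserving semi-conjugacy} is a continuous surjection $\chi\colon Y\to X$ with $\chi\circ\phi_t=\psi_t\circ\chi$ for all $t$.

\begin{definition}[\cite{BW}]
A continuous flow $\psi_t$ without fixed points on a compact metric space is \emph{expansive} if for each $\varepsilon>0$ there is $\delta>0$ with the following property. If $\rho\colon\bR\to\bR$ is continuous, $\rho(0)=0$, and $d(\psi_t x,\psi_{\rho(t)}y)\le\delta$ for all $t$, then $y=\psi_\tau x$ with $|\tau|<\varepsilon$.
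\end{definition}

Gelfert and Ruggiero \cite{GR19} proved that the geodesic flow of a higher genus surface without focal points is time-preserving semi-conjugate to an expansive flow with local product structure on a manifold diffeomorphic to $T_1M$. They deduced that the measure of maximal entropy is unique. Expansive models were later obtained for surfaces with continuous Green bundles \cite{GR23} and, by Mamani \cite{Mam}, for all higher genus surfaces without conjugate points. In higher dimensions, Mamani and Ruggiero \cite{MR} \emph{assume} that the universal covering $\tM$ is a visibility manifold and obtain a model on a compact metric space. They show that this space is a manifold if, in addition, the Green bundles are continuous and there is a hyperbolic closed geodesic.

The visibility assumption contains an old problem. One says that \emph{geodesic rays diverge} if the distance between any two distinct rays issuing from a point of $\tM$ tends to infinity. When $\pi_1(M)$ is Gromov hyperbolic, this is equivalent to visibility \cite{Rug}. Green \cite{Gre} proved divergence for surfaces, and it holds when the Green bundles are continuous \cite{ES}. From dimension three on, the general case is recorded as open in \cite{CKW,PR,Kni25}, even when $M$ also carries a metric of negative curvature. Our main result settles it for hyperbolic fundamental groups in dimension three. It thus gives the theorem of Gelfert and Ruggiero with no condition on the metric besides the absence of conjugate points.

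\begin{thmy}\label{A}
Let $M$ be a $C^\infty$ closed connected Riemannian manifold of dimension $n\ge2$, without conjugate points and with Gromov hyperbolic fundamental group.
\begin{enumerate}
\item[(i)] If $n\le3$, then geodesic rays diverge and $\tM$ is a uniform visibility manifold.
\item[(ii)] If $n\le 3$, or more generally if geodesic rays diverge, then there are a manifold $X$ homeomorphic to $T_1M$, an expansive, topologically mixing flow $\psi_t$ on $X$ with local product structure, and a time-preserving semi-conjugacy $\chi\colon T_1M\to X$ from the geodesic flow $\phi_t$ to $\psi_t$. The map $\chi$ is a uniform limit of homeomorphisms, and $h_{\chi_*\mu}(\psi_1)=h_\mu(\phi_1)$ for every invariant probability measure $\mu$.
\end{enumerate}
\end{thmy}

In particular, Theorem~\ref{A} applies to every metric without conjugate points on a closed hyperbolic $3$-manifold. For visibility manifolds of any dimension, it adds to \cite{MR} the identification of $X$ and the preservation of entropy.

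The statement on entropy comes from a result which needs neither hyperbolicity nor divergence. For $\theta\in T_1\tM$ and $r>0$ let
\[
 Z_r(\theta):=\{\omega\in T_1\tM\colon d(\gamma_\omega(t),\gamma_\theta(t))\le r\text{ for all }t\in\bR\}.
\]

\begin{thmy}\label{B}
Let $M$ be any $C^\infty$ closed Riemannian manifold without conjugate points. Then $Z_r(\theta)$ has zero topological entropy for every $\theta$ and every $r$. In particular, the geodesic flow is entropy-expansive in the sense of Bowen \cite{Bow}.
\end{thmy}

Entropy-expansiveness was known in nonpositive curvature \cite{Kni98}, for surfaces \cite{GKOS,LW}, and for manifolds with bounded asymptote \cite{LW}. In \cite{Kni25} the conclusion of Theorem~\ref{B} appears as a hypothesis.

We turn to measures of maximal entropy. A vector is \emph{expansive} if its geodesic, lifted to $\tM$, is at bounded distance from no other geodesic. Let $\cR_0\subset T_1M$ be the set of such vectors. Green bundles and bounded asymptote are recalled in Section~\ref{ss:green}.

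\begin{thmy}\label{C}
Let $M$ be a $C^\infty$ closed connected Riemannian manifold of dimension $n\ge2$, without conjugate points and with Gromov hyperbolic fundamental group. Assume one of the following:
\begin{enumerate}
\item[(i)] $\cR_0$ has nonempty interior, and either $n\le3$ or geodesic rays diverge;
\item[(ii)] $M$ has bounded asymptote;
\item[(iii)] $n=3$ and the Green bundles are continuous.
\end{enumerate}
Then the geodesic flow has a unique measure of maximal entropy, and this measure is carried by $\cR_0$.
\end{thmy}

For surfaces, uniqueness is due to Climenhaga, Knieper, and War \cite{CKW}. In higher dimensions it was known under various entropy gap assumptions \cite{CKW,MR,Kni25}. Case (i) is the second main theorem of Knieper \cite{Kni25}, as far as uniqueness is concerned, with entropy-expansiveness and residual finiteness removed from the hypotheses, and with divergence removed as well if $n=3$. Cases (ii) and (iii) were known provided that there is a hyperbolic closed geodesic \cite{MR,Wu}. We do not prove divergence for $n\ge4$, and for $n\ge3$ we do not prove uniqueness without one of the conditions (i)--(iii).

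The idea behind Theorem~\ref{A}(i) is to close up two asymptotic rays, approximately, by one and the same covering isometry. The sublevel sets of its displacement function are connected. This forces every intermediate value of a limit of the difference of the two Busemann functions to be critical, and Sard's theorem on a two-dimensional horosphere shows that the difference is constant (Section~\ref{s:div}). The closest precedent is the work of Croke and Schroeder \cite{CS} and of Ivanov and Kapovitch \cite{IK}, who treat two axes of a single isometry. The use of Sard's theorem in low dimensions parallels the results of Mather \cite{Mat} and of Fathi, Figalli, and Rifford \cite{FFR} on the quotient Aubry set. In Sections~\ref{s:quot} and~\ref{s:dyn} we study the quotient of \cite{GR19,MR} in Hopf's coordinates. Theorem~\ref{B} is proved in Section~\ref{s:ent} and refines the entropy estimate of Freire and Ma\~n\'e \cite{FM}. Theorem~\ref{C} is proved in Section~\ref{s:mme}.

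\section{Preliminaries}

\noindent\emph{Standing assumption.} $M$ is a $C^\infty$ closed connected Riemannian manifold of dimension $n\ge2$ without conjugate points.
\medskip

Two points $x,y\in\tM$ are joined by a unique geodesic segment $[x,y]$, which is minimizing and depends continuously on $x,y$. The group $\Gamma$ of covering isometries is torsion-free, since $\tM$ is contractible. We write $P$ for the footpoint map, $\gamma_\theta$ for the geodesic with initial vector $\theta$, and $d_S$ for the Sasaki distance. The geodesic flows of $T_1M$ and $T_1\tM$ are both denoted by $\phi_t$.

\subsection{Busemann functions}

For $\theta\in T_1\tM$ let $b_\theta(x):=\lim_{t\to\infty}\big(d(x,\gamma_\theta(t))-t\big)$. The convergence is locally uniform. There is $K>0$ such that every $b_\theta$ belongs to the class
\[
 \cB:=\{b\in C^1(\tM)\colon |\nabla b|=1,\ \nabla b\text{ is $K$-Lipschitz}\},
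\]
see \cite{Esc} and \cite[Satz 3.5]{Kni86}. This class is invariant under $\Gamma$ and under addition of constants. A sequence in $\cB$ which is bounded at one point has a subsequence converging in $C^1_{\rm loc}$ to an element of $\cB$. Each $b\in\cB$ is $1$-Lipschitz, so the integral curves of $-\nabla b$ are geodesics.

\begin{lemma}\label{l:cal}
Let $b_j\to b$ in $\cB$, let $x_j\to x$, and let $y_j$ satisfy $d(x_j,y_j)\ge1$ and
\[
 b_j(x_j)-b_j(y_j)\ge d(x_j,y_j)-o(1).
\]
Then the initial unit vectors $\theta_j$ of $[x_j,y_j]$ converge to $-\nabla b(x)$.
\end{lemma}

\begin{proof}
The function $t\mapsto b_j(\gamma_{\theta_j}(t))+t$ is nondecreasing, and by hypothesis it increases by $o(1)$ on $[0,1]$. So $b$ decreases at unit rate along $\gamma_\theta|_{[0,1]}$ for each accumulation point $\theta$ of $(\theta_j)$. Hence $\theta=-\nabla b(x)$.
\end{proof}

Taking $b_j=b_\theta$ and $y_j=\gamma_\theta(t_j)$, we see that
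\begin{equation}\label{e:grad}
 \nabla d(\cdot,\gamma_\theta(t))\to\nabla b_\theta\quad\text{locally uniformly as }t\to\infty.
\end{equation}
The \emph{stable} and \emph{unstable leaves} of $\theta$ are the topological $(n-1)$-manifolds
\[
 \cF^\st(\theta):=\{-\nabla b_\theta(x)\colon b_\theta(x)=0\},\qquad \cF^\un(\theta):=-\cF^\st(-\theta).
\]

\subsection{Hyperbolicity in the large}

If $\Gamma$ is Gromov hyperbolic, then so is $\tM$. We use the following standard facts, valid for some $\delta_0>0$ (see \cite[Chapter III.H]{BH}).
\begin{enumerate}
\item[(H1)] For any four points,
\[
d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\,d(x,w)+d(y,z)\}+2\delta_0.
\]
\item[(H2)] Two segments, parametrized linearly by the same interval, whose corresponding endpoints are $D$-close stay within a distance depending only on $D$. The same holds for two asymptotic rays whose initial points are $D$-close. Two quasi-geodesic lines at finite Hausdorff distance are within a Hausdorff distance depending only on their quasi-geodesic constants.
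\item[(H3)] The asymptotic classes of rays form a boundary $\partial\tM$ which compactifies $\tM$. The endpoints $\theta^\pm:=\gamma_\theta(\pm\infty)$ are distinct and continuous in $\theta$, and $\gamma_{\theta_j}(t_j)\to\theta^\pm$ if $\theta_j\to\theta$ and $t_j\to\pm\infty$. Any two distinct points of $\tM\cup\partial\tM$ are joined by a geodesic. Geodesics whose ends converge to two distinct points all meet a fixed compact set.
\item[(H4)] If a curve of length at most $\ell$, where $\ell\ge1$, joins $x$ to $y$, then $[x,y]$ lies in its $(\delta_0\log_2\ell+1)$-neighborhood.
\end{enumerate}
By (H2), geodesic rays diverge if, and only if, distinct rays from a point are never asymptotic.

Recall that $\tM$ is a \emph{uniform visibility manifold} if the angle under which a segment is seen from a point tends to zero, uniformly, as their distance tends to infinity. The first assertion below is due to Ruggiero \cite{Rug}. The second goes back to Eberlein's work \cite{Ebe72}; see \cite[Section 2.2]{GR19} and \cite[Section 2.3]{MR}.

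\begin{theorem}\label{t:vis}
If $\Gamma$ is Gromov hyperbolic and geodesic rays diverge, then $\tM$ is a uniform visibility manifold. If $\tM$ is a uniform visibility manifold, then the geodesic flow on $T_1M$ is topologically mixing.
\end{theorem}

\subsection{Green bundles}\label{ss:green}

For the following facts see \cite{Ebe73,Esc}. In a parallel frame along $\gamma_\theta$ the Jacobi equation reads $J''+R(t)J=0$. On $\theta^\perp$ consider the matrix solutions $Y_T$ and $S$ with
\[
 Y_T(0)=I,\quad Y_T(T)=0,\qquad S(0)=0,\quad S'(0)=I.
\]
The operators $U_T(\theta):=Y_T'(0)$ are symmetric, and $\frac{d}{dT}U_T=(S^*S)^{-1}(T)$. As $T\to\infty$ they increase to a limit $U(\theta)$. There is $\kappa>0$, depending only on $M$, with $\|U\|\le\kappa$ and $\|S'S^{-1}(t)\|\le\kappa$ for $t\ge1$.

We extend $U_T$ and $U$ by zero in the direction of $\theta$. Then $U(t):=U(\phi_t\theta)$ solves the Riccati equation $U'+U^2+R=0$. Define $Y_\theta$ by $Y_\theta'=UY_\theta$ and $Y_\theta(0)=I$. We have
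\begin{equation}\label{e:coc}
 Y_\theta(t)Y_\theta(s)^{-1}=Y_{\phi_s\theta}(t-s),\qquad 1\le\|Y_\theta(t)\|\le e^{\kappa|t|}.
\end{equation}
The graph of $U(\theta)|_{\theta^\perp}$ is the \emph{stable Green subspace} $G^\st_\theta\subset T_\theta T_1M$. Reversing time gives the \emph{unstable} one, $G^\un_\theta$. Both bundles are invariant. The manifold has \emph{bounded asymptote} if $\|Y_\theta(t)\|\le C$ for some $C$, all $\theta$, and all $t\ge0$. This holds in the absence of focal points, and it implies that the Green bundles are continuous \cite[Satz 5.3]{Kni86}.

Let $E^\st$, $E^{\rm c}$, and $E^\un$ be the sums of the Oseledets spaces with negative, zero, and positive exponents.

\begin{theorem}[Freire and Ma\~n\'e \cite{FM}]\label{t:FM}
Almost everywhere with respect to any invariant probability measure,
\[
 E^\st\subset G^\st\subset E^\st\oplus E^{\rm c},\qquad E^\un\subset G^\un\subset E^\un\oplus E^{\rm c}.
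\]
In particular, $\frac1t\log\|Y_\theta(t)\|\to0$ almost everywhere as $t\to+\infty$.
\end{theorem}

These properties are flow-invariant. By averaging over $t\in[0,1]$, they also hold for measures which are only $\phi_1$-invariant. The next lemma is known \cite{ES,Esc}, and we include its short proof.

\begin{lemma}\label{l:cont}
Suppose that the Green bundles are continuous. Then geodesic rays diverge. Each $b_\theta$ is $C^2$, and the time-$t$ map of $-\nabla b_\theta$ has differential $Y_\omega(t)$ at $x$, where $\omega=-\nabla b_\theta(x)$. The stable and unstable leaves are $C^1$ and tangent to $G^\st$ and $G^\un$.
\end{lemma}

\begin{proof}
By Dini's theorem, $U_T\to U$ uniformly. So $\int_T^\infty\|S^{-1}\|^2\le{\rm tr}(U-U_T)$ tends to $0$ uniformly. Since $\log\|S^{-1}(t)\|$ is $\kappa$-Lipschitz for $t\ge1$, also $\|S^{-1}(T)\|\to0$ uniformly. This is the norm of the differential of the radial projection $\tM\setminus\{p\}\to P^{-1}(p)$ at distance $T$ from $p$, and divergence follows.

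The covariant derivative of $-\nabla d(\cdot,y)$ at $x$ is $U_{d(x,y)}(\omega)$, where $\omega$ points from $x$ to $y$. By \eqref{e:grad} and the uniform convergence of $U_T$, the field $-\nabla b_\theta$ is $C^1$ with covariant derivative $U(-\nabla b_\theta)$. This gives the remaining assertions.
\end{proof}

\section{The divergence of geodesic rays}\label{s:div}

In this section we prove the following.

\begin{theorem}\label{t:bus}
Suppose that $n\le3$ and that $\Gamma$ is Gromov hyperbolic. If $\theta,\theta'\in T_1\tM$ define asymptotic rays, then $b_\theta-b_{\theta'}$ is constant.
\end{theorem}

We need two ingredients. The first is due to Croke and Schroeder \cite{CS}; see the proof of \cite[Lemma 2.2]{IK}. It holds because a displacement function has no critical points besides its minima.

\begin{lemma}\label{l:CS}
Let $k\in\Gamma\setminus\{{\rm id}\}$ and $c>\min_x d(x,kx)$. Then the set $\{x\in\tM\colon d(x,kx)\le c\}$ is connected.
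\end{lemma}

The second is the only place in the proof where the dimension matters.

\begin{lemma}\label{l:sard}
If $n\le3$ and $\beta,\beta'\in\cB$, then the critical values of $u=\beta-\beta'$ form a set of measure zero.
\end{lemma}

\begin{proof}
Let $\nabla u(q)=0$. The geodesic tangent to $-\nabla\beta(q)=-\nabla\beta'(q)$ is an integral curve of both fields. So it consists of critical points of $u$, and $u$ is constant on it. It meets $H:=\beta^{-1}(0)$, hence $u(q)$ is a critical value of $u|_H$.

Now $H$ is a $C^{1,1}$ manifold of dimension at most two, and $u|_H$ is $C^{1,1}$. By the theorem of Bates \cite{Bat}, the critical values of a $C^{1,1}$ function of two real variables have measure zero. In one variable this is Sard's theorem.
\end{proof}

\subsection{Closing up two asymptotic rays}

Let $\theta,\theta'$ be as in Theorem~\ref{t:bus}, with geodesics $\gamma,\gamma'$ and Busemann functions $b,b'$. Choose $t_i\to\infty$ and $g_i\in\Gamma$ so that the points $g_i^{-1}\gamma(t_i)$ stay in a compact set. Then so do the points $g_i^{-1}\gamma'(t_i)$. The functions
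\[
 \beta_i:=b\circ g_i+t_i,\qquad \beta_i':=b'\circ g_i+t_i
\]
belong to $\cB$ and vanish at $g_i^{-1}\gamma(t_i)$ and $g_i^{-1}\gamma'(t_i)$, respectively. After passing to a subsequence and renumbering, we have $\ell_i:=t_{i+1}-t_i\to\infty$ and
\[
 \theta_i:=g_i^{-1}\phi_{t_i}\theta\to\theta_\infty,\qquad g_i^{-1}\gamma'(t_i)\to p',\qquad \beta_i\to\beta,\qquad\beta_i'\to\beta'.
\]
Put $p:=P\theta_\infty$, $u:=\beta-\beta'$, and $k_i:=g_i^{-1}g_{i+1}$.

\begin{lemma}\label{l:osc}
We have $u(p)\le b-b'\le u(p')$ on $\tM$.
\end{lemma}

\begin{proof}
Since $b(\gamma(t_i))=-t_i$, for every $x$ we have
\[
 b'(x)\le d(x,\gamma(t_i))+b'(\gamma(t_i))
 =\big(d(x,\gamma(t_i))-t_i\big)-(\beta_i-\beta_i')(P\theta_i).
\]
In the limit, $b'(x)\le b(x)-u(p)$. Exchanging the two rays gives the other inequality.
\end{proof}

The isometry $k_i$ sends $g_{i+1}^{-1}\gamma(t_{i+1})$ to $g_i^{-1}\gamma(t_{i+1})$, which is at distance $\ell_i$ from $g_i^{-1}\gamma(t_i)$. The same holds for $\gamma'$. Hence $d(p,k_ip)$ and $d(p',k_ip')$ are both $\ell_i+o(1)$. Choose $\varepsilon_i\to0$ so that both are smaller than $\ell_i+\varepsilon_i$, and let
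\[
 \Sigma_i:=\{q\in\tM\colon d(q,k_iq)\le\ell_i+\varepsilon_i\}.
\]
This set contains $p$ and $p'$. For large $i$ it is connected, by Lemma~\ref{l:CS}.

\begin{lemma}\label{l:crit}
If $q_i\in\Sigma_i$ and $q_i\to q$ along a subsequence, then $\nabla u(q)=0$.
\end{lemma}

\begin{proof}
By definition, $\beta_i\circ k_i=\beta_{i+1}-\ell_i$. Therefore
\[
 \beta_i(q_i)-\beta_i(k_iq_i)=\ell_i+\beta_i(q_i)-\beta_{i+1}(q_i)=\ell_i+o(1)\ge d(q_i,k_iq_i)-o(1).
\]
In particular $d(q_i,k_iq_i)\to\infty$. By Lemma~\ref{l:cal}, the initial vectors of $[q_i,k_iq_i]$ converge to $-\nabla\beta(q)$. The same argument with $\beta_i'$ shows that they converge to $-\nabla\beta'(q)$.
\end{proof}

\subsection{Confinement to a fixed ball}

The sets $\Sigma_i$ are unbounded, while Lemma~\ref{l:crit} gives information only on compact sets. Hyperbolicity closes this gap. For $q\in\Sigma_i$ consider the broken geodesic
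\[
 L_i(q):=\bigcup_{m\in\mathbb Z}k_i^m[q,k_iq].
\]
It is contained in $\Sigma_i$. Indeed, $\Sigma_i$ is $k_i$-invariant, and for $x\in[q,k_iq]$ we have $d(x,k_ix)\le d(x,k_iq)+d(k_iq,k_ix)=d(q,k_iq)$.

\begin{lemma}\label{l:conf}
There are $D'>D>d(p,p')$ with the following property. For all large $i$ and all $q\in\Sigma_i$, the set $L_i(q)\cap B(p,D)$ is nonempty and lies on a single subarc of $L_i(q)$ contained in $B(p,D')$.
\end{lemma}

\begin{proof}
We have $k_i\theta_{i+1}=\phi_{\ell_i}\theta_i$ and $k_i^{-1}\theta_i=\phi_{-\ell_i}\theta_{i+1}$. By (H3), $k_i^{\pm1}p\to\theta_\infty^\pm$, and so the segments $[k_i^{-1}p,k_ip]$ meet a fixed ball around $p$. Write $a_m:=d(p,k_i^mp)$. Then $a_2\ge2a_1-C$, with $C$ independent of $i$. For $m\ge1$, (H1) applied to the points $p$, $k_i^mp$, $k_i^{m-1}p$, $k_i^{m+1}p$ gives
\[
 \max\{a_{m-1},a_{m+1}\}\ge a_m+a_1-C-2\delta_0.
\]
For large $i$ we have $a_1>C+2\delta_0$, and induction yields $a_{m+1}-a_m\ge a_1-C-2\delta_0$. For any $q$, the sequence $d(q,k_i^mq)$ is subadditive and has the same growth rate as $a_m$. So there is $C_1>0$, independent of $i$, such that
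\[
 d(q,k_i^mq)\ge m(\ell_i+\varepsilon_i-C_1)\quad\text{for all }q\in\tM,\ m\ge1.
\]

Let $q\in\Sigma_i$. The sides of $L_i(q)$ have a common length $\ell$ between $\ell_i+\varepsilon_i-C_1$ and $\ell_i+\varepsilon_i$. A subarc of length $s$ lies in $m\le s/\ell+2$ consecutive sides, whose total length exceeds the distance between their ends by at most $mC_1$. For large $i$, the ends of the subarc are thus at distance at least
\begin{equation}\label{e:qg}
 s-mC_1\ge s/2-2C_1.
\end{equation}
So the lines $L_i(q)$ are quasi-geodesics with uniform constants. The lines $L_i(q)$ and $L_i(p)$ are $k_i$-periodic, hence at finite Hausdorff distance. Now (H2) provides $D$. By \eqref{e:qg}, subarcs with both ends in the closure of $B(p,D)$ have length at most $4D+4C_1$, which provides $D'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bus}]
Suppose that $b-b'$ is not constant. Then $u(p)<u(p')$ by Lemma~\ref{l:osc}. By Lemma~\ref{l:sard}, $u$ has a regular value $c$ with $u(p)<c<u(p')$. By Lemma~\ref{l:crit} and compactness, for large $i$ the function $u$ omits the value $c$ on $\Sigma_i\cap B(p,D')$. Fix such an $i$.

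Let $\Sigma^\pm$ be the set of $q\in\Sigma_i$ such that $L_i(q)$ meets the open set
\[
 \{x\in B(p,D)\colon\pm(u(x)-c)>0\}.
\]
Both sets are open in $\Sigma_i$, since segments depend continuously on their ends. By Lemma~\ref{l:conf} they cover $\Sigma_i$. They are disjoint, because $u-c$ has no zero on the subarc given by that lemma. Finally, $p\in\Sigma^-$ and $p'\in\Sigma^+$. This contradicts the connectedness of $\Sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(i)]
If $\theta$ and $\theta'$ have the same footpoint $x$ and define asymptotic rays, then $\theta=-\nabla b_\theta(x)=-\nabla b_{\theta'}(x)=\theta'$. So geodesic rays diverge, and Theorem~\ref{t:vis} gives visibility.
\end{proof}

\section{The quotient manifold}\label{s:quot}

In this section and the next, $n$ is arbitrary, $\Gamma$ is Gromov hyperbolic, and geodesic rays diverge.

The map $\theta\mapsto(P\theta,\theta^+)$ is a continuous proper bijection from $T_1\tM$ to $\tM\times\partial\tM$, hence a homeomorphism. Let $V$ be its inverse. In particular, $\partial\tM$ is an $(n-1)$-sphere. By \eqref{e:grad} and (H2), $-\nabla b_\theta=V(\cdot,\theta^+)$. Fix $o\in\tM$. Then $b_\eta:=b_\theta-b_\theta(o)$ depends only on $\eta=\theta^+$, and $b_\eta(x)$ is continuous in $(\eta,x)$.

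\begin{definition}
Let $\bar X:=\{(\xi,\eta,s)\in\partial\tM\times\partial\tM\times\bR\colon\xi\ne\eta\}$. For $\theta\in T_1\tM$, $t\in\bR$, and $g\in\Gamma$ put
\begin{gather*}
 \bar\chi(\theta):=(\theta^-,\theta^+,-b_{\theta^+}(P\theta)),\qquad
 \bar\psi_t(\xi,\eta,s):=(\xi,\eta,s+t),\\
 g(\xi,\eta,s):=(g\xi,g\eta,s+b_\eta(g^{-1}o)).
\end{gather*}
\end{definition}

The map $\bar\chi$ is continuous and surjective, and $\bar\chi\circ\phi_t=\bar\psi_t\circ\bar\chi$. Since $b_{g\eta}(gx)=b_\eta(x)-b_\eta(g^{-1}o)$, the last formula defines an action of $\Gamma$ which commutes with $\bar\psi_t$ and makes $\bar\chi$ equivariant. We obtain a flow $\psi_t$ on $X:=\bar X/\Gamma$ and a time-preserving semi-conjugacy $\chi\colon T_1M\to X$. The fiber
\[
 \cI(\theta):=\bar\chi^{-1}(\bar\chi(\theta))
\]
consists of the vectors in $\cF^\st(\theta)$ whose geodesics are bi-asymptotic to $\gamma_\theta$. So $\chi$ collapses exactly the equivalence classes of \cite{GR19}, and $\theta$ is expansive if, and only if, $\cI(\theta)=\{\theta\}$.

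\begin{theorem}\label{t:man}
The space $X$ is a closed topological manifold, and $\chi$ is a uniform limit of homeomorphisms from $T_1M$ to $X$.
\end{theorem}

A compact subset of a manifold is \emph{cell-like} if it can be contracted to a point inside each of its neighborhoods. This property does not depend on the embedding, and it implies connectedness \cite{Lac}.

\begin{lemma}\label{l:cell}
The map $\bar\chi$ is proper and its fibers are cell-like.
\end{lemma}

\begin{proof}
Let $\bar\chi(\theta)$ range in a compact set. By (H3), the geodesics $\gamma_\theta$ meet a fixed ball. The functions $b_{\theta^+}$ are uniformly bounded on this ball, and $b_{\theta^+}$ changes at unit rate along $\gamma_\theta$. Since $b_{\theta^+}(P\theta)$ is bounded, so is $P\theta$. Thus $\bar\chi$ is proper.

Fix $\theta$ and a neighborhood $W$ of $\cI=\cI(\theta)$. By (H2), there is $Q$ with $\cI\subset Z_Q(\theta)$. For $T>Q$, $\omega\in\cI$, and $\sigma\in[0,1]$, let $x^\pm$ be the point at fraction $\sigma$ of the segment from $\gamma_\omega(\pm T)$ to $\gamma_\theta(\pm T)$. Let $m_T(\omega,\sigma)$ be the unit tangent vector of $[x^-,x^+]$ at its midpoint. Then $m_T$ is continuous, $m_T(\omega,0)=\omega$, and $m_T(\omega,1)=\theta$.

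By (H2), all these vectors lie in one compact set, and each of their accumulation points as $T\to\infty$ has endpoints $\theta^\pm$. The continuous map $\Pi(\omega):=\phi_{b_\theta(P\omega)}(\omega)$ sends every vector with these endpoints into $\cI$, and it fixes $\cI$ pointwise. So for large $T$ the homotopy $\Pi\circ m_T$ contracts $\cI$ inside $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:man}]
Since $\bar\chi$ is a proper equivariant surjection, $\Gamma$ acts properly discontinuously and cocompactly on $\bar X$. The action is free because $\Gamma$ is torsion-free. As $\bar X$ is open in $S^{n-1}\times S^{n-1}\times\bR$, the quotient $X$ is a closed manifold of dimension $2n-1$.

By freeness, each fiber of $\bar\chi$ projects homeomorphically onto a fiber of $\chi$. So the fibers of $\chi$ are cell-like. A continuous surjection with cell-like fibers between closed topological manifolds of the same dimension, other than four, is a uniform limit of homeomorphisms. This is the theorem of Siebenmann \cite{Sie}. In dimension three it goes back to Armentrout \cite{Arm} and requires that the domain contain no fake cube, which is true of $T_1M$. Since $2n-1\ne4$, the theorem applies to $\chi$.
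\end{proof}

\section{The dynamics of the model flow}\label{s:dyn}

We transport the Sasaki metric to $X$ by a homeomorphism and lift it to a $\Gamma$-invariant distance $\bar d$ on $\bar X$. For $x\in X$, let $W^\sst_\varepsilon(x)$ be the set of $y$ such that $d(\psi_tx,\psi_ty)$ is at most $\varepsilon$ for $t\ge0$ and tends to $0$ as $t\to\infty$. Define $W^\uun_\varepsilon(x)$ by reversing time. The flow has \emph{local product structure} if for each small $\varepsilon>0$ there is $\delta>0$ such that, whenever $d(x,y)\le\delta$, exactly one $\tau\in[-\varepsilon,\varepsilon]$ satisfies $W^\sst_\varepsilon(\psi_\tau x)\cap W^\uun_\varepsilon(y)\ne\emptyset$.

The next result is due to Mamani and Ruggiero \cite[Theorem 1.1]{MR}. We give a proof in our coordinates.

\begin{theorem}\label{t:dyn}
The flow $\psi_t$ is expansive, topologically mixing, and has local product structure.
\end{theorem}

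By properness and cocompactness, for any two sequences of vectors,
\begin{equation}\label{e:coarse}
 \sup_jd(P\theta_j,P\omega_j)<\infty\iff\sup_j\bar d(\bar\chi\theta_j,\bar\chi\omega_j)<\infty.
\end{equation}
For $x=(\xi,\eta,s)$ put $s^+(x):=s$ and $s^-(x):=s+\min(b_\xi+b_\eta)$. The function $b_\theta+b_{-\theta}$ is nonnegative and vanishes at $P\theta$. Hence $s^-(\bar\chi\theta)=b_{\theta^-}(P\theta)$, and $s^-$ is continuous because $\bar\chi$ is a quotient map. Let $\bar W^\sst(x)$ be the set of points with the same $\eta$ and $s^+$ as $x$, and let $\bar W^\uun(x)$ be the set of points with the same $\xi$ and $s^-$. The preimages of these sets under $\bar\chi$ are the stable and unstable leaves. In particular,
\[
 \cI(\theta)=\cF^\st(\theta)\cap\cF^\un(\theta).
\]

\begin{lemma}\label{l:contr}
If $z_j\in\bar W^\sst(x_j)$, the distances $\bar d(x_j,z_j)$ are bounded, and $t_j\to+\infty$, then $\bar d(\bar\psi_{t_j}x_j,\bar\psi_{t_j}z_j)\to0$. The same holds for $\bar W^\uun$ with $t_j\to-\infty$.
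\end{lemma}

\begin{proof}
Let $x_j=\bar\chi\theta_j$ and $z_j=\bar\chi\omega_j$. By \eqref{e:coarse} and (H2), $d(\gamma_{\theta_j}(t),\gamma_{\omega_j}(t))\le Q$ for some $Q$, all $j$, and all $t\ge0$. Every subsequence has a further subsequence along which $g_j\phi_{t_j}\theta_j\to\theta$ and $g_j\phi_{t_j}\omega_j\to\omega$ for suitable $g_j\in\Gamma$. Then $\omega\in Z_Q(\theta)$, so $\omega^\pm=\theta^\pm$. By continuity, $\bar\chi\theta$ and $\bar\chi\omega$ also have the same coordinate $s^+$. Hence they coincide, which proves the claim. The unstable case is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dyn}]
Mixing passes to factors, so it follows from Theorem~\ref{t:vis}.

Let $\varepsilon>0$. By cocompactness there is $\delta>0$, smaller than the injectivity radius of $X$, such that for $x,y\in\bar X$ with $\bar d(x,y)\le\delta$:
\begin{enumerate}
\item[(a)] the endpoints of $y$ are not those of $x$ in reverse order;
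\item[(b)] if $y=\bar\psi_\tau x$, then $|\tau|<\varepsilon$.
\end{enumerate}
Two orbits in $X$ which stay $\delta$-close after reparametrization lift to orbits of points $x,y\in\bar X$ with the same property. By \eqref{e:coarse}, each endpoint of $x$ is an endpoint of $y$. By (a) and (b), $y=\bar\psi_\tau x$ with $|\tau|<\varepsilon$. This proves expansiveness.

For nearby points $x=(\xi,\eta,s)$ and $y=(\xi',\eta',s')$, let $z$ be the point with endpoints $\xi',\eta$ and with $s^-(z)=s^-(y)$. Then $\tau:=s^+(z)-s$ is the only number for which $\bar W^\sst(\bar\psi_\tau x)$ meets $\bar W^\uun(y)$, and the intersection is $\{z\}$. The pair $(z,\tau)$ is continuous and equivariant in $(x,y)$, and it equals $(x,0)$ if $y=x$. So it is uniformly close to $(x,0)$ when $\bar d(x,y)$ is small. Lemma~\ref{l:contr} for large times, and uniform continuity for bounded times, show that $z$ then projects into $W^\sst_\varepsilon(\psi_\tau x)\cap W^\uun_\varepsilon(y)$.

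For the uniqueness of $\tau$, it suffices to check that for small $\varepsilon$ the sets $W^\sst_\varepsilon$ and $W^\uun_\varepsilon$ lift into $\bar W^\sst$ and $\bar W^\uun$. Suppose that $\bar d(\bar\psi_tw,\bar\psi_tx)\to0$ as $t\to\infty$. By \eqref{e:coarse}, $w\in\bar W^\sst(\bar\psi_ax)$ for some $a$. Lemma~\ref{l:contr} gives $\bar d(\bar\psi_{t+a}x,\bar\psi_tx)\to0$, and (b) forces $a=0$. The unstable case is the same.
\end{proof}

\section{The entropy of strips}\label{s:ent}

For the proof of Theorem~\ref{B} only the standing assumption is in force. We show that a typical long geodesic segment is controlled by its endpoints, with a subexponential loss. Consequently all the entropy comes from the homotopy classes of segments.

\subsection{Dependence on the endpoints}

For an integer $N\ge1$ let
\[
 \Lambda_N(\theta):=\max_{0\le s\le t\le N}\|Y_\theta(t)Y_\theta(s)^{-1}\|\ge1.
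\]

\begin{lemma}\label{l:sub}
For every $\phi_1$-invariant probability measure $\mu$ on $T_1M$ we have $\frac1N\int\log\Lambda_N\,d\mu\to0$.
\end{lemma}

\begin{proof}
For an integer $L\ge1$ put $f_L(\theta):=\log\|Y_\theta(L)\|\in[0,\kappa L]$. Cutting $[s,t]$ at the multiples of $L$ and using \eqref{e:coc}, we get
\[
 \log\Lambda_N\le2\kappa L+\sum_{0\le j<N/L}f_L\circ\phi_{jL}.
\]
So the upper limit in question is at most $\frac1L\int f_L\,d\mu$. This tends to $0$ as $L\to\infty$, by Theorem~\ref{t:FM} and bounded convergence.
\end{proof}

\begin{lemma}\label{l:end}
There is $C_0\ge1$, depending only on $M$, with the following property. Let $\theta,\omega\in T_1\tM$, $A:=C_0N^2\Lambda_N(\theta)^2$, and $0<\rho\le A^{-3}$. If $d(\gamma_\omega(t),\gamma_\theta(t))\le\rho$ for $t=0$ and $t=N$, then
\[
 d_S(\phi_t\omega,\phi_t\theta)\le C_0A\rho\quad\text{for all }t\in[0,N].
\]
\end{lemma}

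\begin{proof}
We work in a parallel orthonormal frame along $\gamma_\theta$. Let $\|\cdot\|_0$ and $\|\cdot\|_1$ be the $C^0$ and $C^1$ norms on $[0,N]$.

Suppose first that $J''+RJ=f$ and $J(0)=J(N)=0$. Integration by parts and the Riccati equation give
\[
 \int_0^N|J'-UJ|^2=\int_0^N\big(|J'|^2-\langle RJ,J\rangle\big)=-\int_0^N\langle f,J\rangle\le N\|f\|_0\|J\|_0.
\]
On the other hand,
\[
 J(t)=\int_0^tY_\theta(t)Y_\theta(s)^{-1}(J'-UJ)(s)\,ds,
\]
so that $\|J\|_0^2\le N\Lambda_N^2\int_0^N|J'-UJ|^2$. Hence $\|J\|_0\le N^2\Lambda_N^2\|f\|_0$. General boundary values are handled by subtracting an affine function. Moreover, $R$ is uniformly bounded and $\|J'\|_0\le2\|J\|_0+\|J''\|_0$. So for large $C_0$ every solution of $J''+RJ=f$ satisfies
\begin{equation}\label{e:lin}
 \|J\|_1\le A\big(\|f\|_0+|J(0)|+|J(N)|\big).
\end{equation}
In particular, the linear boundary value problem is uniquely solvable.

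For small $\|J\|_1$, the curve $t\mapsto\exp_{\gamma_\theta(t)}J(t)$ is a geodesic if, and only if,
\[
 J''+RJ=F(t,J,J'),
\]
where $F$ is smooth and vanishes together with its first derivatives at $(J,J')=0$. It depends on $\theta$ and $t$ only through a point of the compact frame bundle of $M$. So there are $r_0,C>0$, depending only on $M$, such that for $r\le r_0$ the map $J\mapsto F(\cdot,J,J')$ is $Cr$-Lipschitz from the ball $\|J\|_1\le r$ to $C^0$.

Take $r:=4A\rho\le4A^{-2}$. For large $C_0$ we have $r\le r_0$ and $ACr\le1/2$. For $J$ in this ball, let $\mathcal TJ$ solve the linear equation with right-hand side $F(\cdot,J,J')$ and boundary values $\exp_{\gamma_\theta(t)}^{-1}\gamma_\omega(t)$ at $t=0,N$. By \eqref{e:lin}, $\mathcal T$ is a $\frac12$-contraction and $\|\mathcal T0\|_1\le r/2$. So $\mathcal T$ has a fixed point in the ball. It defines a geodesic on $[0,N]$ with the same endpoints as $\gamma_\omega$. By uniqueness of geodesics in $\tM$, this geodesic is $\gamma_\omega$. Thus $d_S(\phi_t\omega,\phi_t\theta)$ is at most a uniform multiple of $r$.
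\end{proof}

\subsection{Entropy and homotopy classes}

Fix a bounded Borel fundamental domain $\mathcal D\subset\tM$. Given $\theta\in T_1M$, let $\bar\theta$ be its lift with footpoint in $\mathcal D$, and define $\alpha_N(\theta)\in\Gamma$ by $\gamma_{\bar\theta}(N)\in\alpha_N(\theta)\mathcal D$. Let $\cQ_N$ be the finite partition of $T_1M$ by the values of $\alpha_N$. For a partition $\cP$ write $\cP^N:=\bigvee_{j=0}^{N-1}\phi_{-j}\cP$.

\begin{proposition}\label{p:hom}
Let $\mu$ be a $\phi_1$-invariant probability measure and let $\cP$ be a finite partition with $\mu(\partial\cP)=0$. Then $H_\mu(\cP^N\mid\cQ_N)=o(N)$. Moreover,
\[
 h_\mu(\phi_1)=\lim_{N\to\infty}\frac1NH_\mu(\cQ_N).
\]
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. Split $\mathcal D$ into $O(e^{n\varepsilon N})$ Borel pieces of diameter at most $e^{-\varepsilon N}$. Refine $\cQ_N$ to a partition $\cQ_N'$ by recording the pieces which contain $\gamma_{\bar\theta}(0)$ and $\alpha_N(\theta)^{-1}\gamma_{\bar\theta}(N)$. Then
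\begin{equation}\label{e:ref}
 H_\mu(\cQ'_N\mid\cQ_N)\le2n\varepsilon N+O(1).
\end{equation}
Let $G_N:=\{\Lambda_N\le e^{\varepsilon N/7}\}$. By Lemma~\ref{l:sub}, $\mu(G_N)\to1$. For large $N$, Lemma~\ref{l:end} applies at every point of $G_N$ with $\rho=e^{-\varepsilon N}$. So there are numbers $r_N\to0$ such that, if an atom $E$ of $\cQ_N'$ meets $G_N$, then $\phi_jE$ has diameter at most $r_N$ for $0\le j\le N$.

Such a set $\phi_jE$ lies either in one atom of $\cP$ or in the closed $2r_N$-neighborhood $B_N$ of $\partial\cP$. By invariance of $\mu$,
\[
 H_\mu(\phi_{-j}\cP\mid\cQ_N')\le\big(1-\mu(G_N)+\mu(B_N)\big)\log\#\cP.
\]
The right-hand side is independent of $j$ and tends to $0$. Summing over $j$ gives $H_\mu(\cP^N\mid\cQ_N')=o(N)$. Since $\varepsilon$ is arbitrary, \eqref{e:ref} yields the first assertion.

Taking $\cP$ of arbitrarily small diameter, we get $h_\mu(\phi_1)\le\liminf\frac1NH_\mu(\cQ_N)$. Conversely, $\alpha_N(\theta)=\alpha_1(\theta)\alpha_1(\phi_1\theta)\cdots\alpha_1(\phi_{N-1}\theta)$. So $(\cQ_1)^N$ refines $\cQ_N$, and $\limsup\frac1NH_\mu(\cQ_N)\le h_\mu(\phi_1)$.
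\end{proof}

We use the conditional variational principle \cite{LeW,DS}. If $\pi$ is a factor map between homeomorphisms $f$ and $f'$ of compact metric spaces, both of finite entropy, then
\begin{equation}\label{e:var}
 \sup_yh(f,\pi^{-1}(y))=\sup_m\big(h_m(f)-h_{\pi_*m}(f')\big),
\end{equation}
where $m$ runs over the $f$-invariant probability measures.

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\cZ\subset T_1M\times T_1M$ be the set of pairs $(\theta,\omega)$ having lifts with $\bar\omega\in Z_r(\bar\theta)$. It is compact and invariant under $f=\phi_1\times\phi_1$. Let $m$ be an invariant probability measure on $\cZ$, with marginals $\mu$ and $\mu'$.

The set $\Gamma_r:=\{g\in\Gamma\colon d(\mathcal D,g\mathcal D)\le r\}$ is finite, and $\alpha_N(\omega)\in\Gamma_r\,\alpha_N(\theta)\,\Gamma_r$ for $(\theta,\omega)\in\cZ$. Hence $H_m(\cQ_N\times\cQ_N)\le H_\mu(\cQ_N)+2\log\#\Gamma_r$. Let $\cP$ and $\cP'$ be finite partitions with $\mu(\partial\cP)=\mu'(\partial\cP')=0$. By Proposition~\ref{p:hom},
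\begin{align*}
 H_m(\cP^N\times(\cP')^N)&\le H_m(\cQ_N\times\cQ_N)+H_\mu(\cP^N\mid\cQ_N)+H_{\mu'}((\cP')^N\mid\cQ_N)\\
 &\le Nh_\mu(\phi_1)+o(N).
\end{align*}
Letting the diameters tend to zero, we get $h_m(f)\le h_\mu(\phi_1)$.

By \eqref{e:var}, all fibers of the first projection $\cZ\to T_1M$ have zero entropy. These fibers are the projections of the sets $Z_r(\bar\theta)$ to $T_1M$. Finally, a compact subset of $T_1\tM$ has the same entropy as its projection. Indeed, it is a finite union of small pieces, and on a small piece the Bowen balls of small radius correspond under the covering map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(ii)]
Geodesic rays diverge, by hypothesis or by part (i). Theorems~\ref{t:man} and~\ref{t:dyn} give everything except the statement on entropy. Each $\cI(\theta)$ lies in some $Z_r(\theta)$. So the fibers of $\chi$ have zero entropy by Theorem~\ref{B}, and \eqref{e:var} gives $h_\mu(\phi_1)=h_{\chi_*\mu}(\psi_1)$.
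\end{proof}

\section{Uniqueness of the measure of maximal entropy}\label{s:mme}

In each case of Theorem~\ref{C} geodesic rays diverge, by hypothesis, by Theorem~\ref{A}(i), or by Lemma~\ref{l:cont}. So the model flow is available.

\subsection{Lifting the measure of the model}

An expansive, topologically mixing flow with local product structure on a compact metric space has the specification property \cite[Section 6.1]{GR19}. By Franco's theorem \cite{Fra} it has a unique measure of maximal entropy, which is ergodic and has full support; see also \cite[Corollary 6.6]{GR19} and \cite[Section 7]{Mam}. Let $\nu$ be this measure for $\psi_t$.

Let $X_0:=\chi(\cR_0)$ be the set of points with a single preimage. It is invariant. It is a $G_\delta$ set, since the diameter of the fibers is upper semi-continuous.

\begin{proposition}\label{p:lift}
The measures of maximal entropy of the geodesic flow are exactly the invariant measures $\mu$ with $\chi_*\mu=\nu$. If $\nu(X_0)>0$, there is only one, and it is carried by $\cR_0$. This happens whenever $\cR_0$ has nonempty interior.
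\end{proposition}

\begin{proof}
Every invariant measure on $X$ has an invariant lift, and $\chi_*$ preserves entropy. This gives the first assertion. If $\nu(X_0)>0$, then $\nu(X_0)=1$ by ergodicity. Every lift is then carried by $\cR_0=\chi^{-1}(X_0)$, where $\chi$ is injective, so the lift is unique. Finally, if $O\subset\cR_0$ is open and nonempty, then $\chi(O)=X\setminus\chi(T_1M\setminus O)$ is open and has positive measure.
\end{proof}

\subsection{Bounded asymptote}

The idea of comparing the cross sections of strips along recurrent orbits was used by Ricks \cite{Ric} for CAT(0) spaces. Here we combine it with invariance of domain.

\begin{proposition}\label{p:ba}
Suppose that $M$ has bounded asymptote. Then every point of $X$ whose forward orbit accumulates on all of $X$ belongs to $X_0$.
\end{proposition}

\begin{proof}
Let $x=\bar\chi(\theta)$ be a lift of such a point, and let $\cI:=\cI(\theta)$. On leaves and fibers we use the distance between footpoints. By Lemma~\ref{l:cont}, there is $C$ such that for all $t\ge0$ the map $\phi_t$ is $C$-Lipschitz on stable leaves and $\phi_{-t}$ is $C$-Lipschitz on unstable leaves. So every map $g\phi_t$, with $g\in\Gamma$ and $t\in\bR$, is $C$-bi-Lipschitz on each fiber.

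Call a map from one fiber into another a \emph{limit map} if it is a uniform limit of maps $g_j\phi_{t_j}$. Limit maps are $C$-bi-Lipschitz embeddings. By a diagonal argument, compositions of limit maps are limit maps. Every limit map $f\colon\cI\to\cI$ is onto. Otherwise some $\omega$ would be at distance $a>0$ from $f(\cI)$, and the points $f^j\omega$ would be pairwise $a/C$ apart, contradicting compactness. Moreover, since the orbit of $x$ is dense modulo $\Gamma$, the Arzel\`a--Ascoli theorem gives a limit map from $\cI$ into any given fiber. Here and below, convergence of footpoints and of forward endpoints implies convergence of vectors, by continuity of $V$.

Choose $t_j\to+\infty$ and $g_j\in\Gamma$ with $g_j\bar\psi_{t_j}x\to x$. Along a subsequence, the maps $g_j\phi_{t_j}$ converge locally uniformly on $\cF^\st(\theta)$ to a continuous map $\Phi$. By Lemma~\ref{l:contr}, $\Phi$ takes values in $\cI$. Its restriction to any fiber $\cI'\subset\cF^\st(\theta)$ is a limit map, hence injective. This restriction is also onto $\cI$, because its composition with a limit map $\cI\to\cI'$ is onto. Therefore
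\[
 (\bar\chi,\Phi)\colon\cF^\st(\theta)\to\bar W^\sst(x)\times\cI
\]
is a continuous proper bijection, and so a homeomorphism.

Now $\bar W^\sst(x)$ is homeomorphic to $\partial\tM\setminus\{\theta^+\}$, that is, to $\bR^{n-1}$. By invariance of domain, each set $\Phi^{-1}(\omega)$ is open in the $(n-1)$-manifold $\cF^\st(\theta)$. It meets $\cI$ in exactly one point, so $\cI$ is discrete. By Lemma~\ref{l:cell}, $\cI$ is connected, hence a point.
\end{proof}

\subsection{Continuous Green bundles in dimension three}

We integrate the intersection of the Green bundles, as Ballmann, Brin, and Eberlein \cite{BBE} do in nonpositive curvature.

\begin{proposition}\label{p:rank}
If $n=3$ and the Green bundles are continuous, then $\cR_1:=\{\theta\colon G^\st_\theta\cap G^\un_\theta=0\}$ is a nonempty open subset of $\cR_0$.
\end{proposition}

\begin{proof}
The set $\cR_1$ is open by continuity. If $\theta\in\cR_1$, then its stable and unstable leaves are $C^1$ and have no common tangent at $\theta$, by Lemma~\ref{l:cont}. So $\theta$ is isolated in the connected set $\cI(\theta)$, and $\theta\in\cR_0$. Suppose, for a contradiction, that $\cR_1$ is empty.

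\smallskip
\emph{Step 1. A $C^1$ arc $c\colon[0,1]\to\cF^\un(\theta)$ which is tangent to $G^\st$ lies in one fiber.}
The functions $f_N(\omega)=\log\|Y_\omega(N)\|$ are continuous and subadditive. By Schreiber's theorem \cite{Sch}, the limit of $\frac1N\max f_N$ equals the supremum, over ergodic measures $\mu$, of $\lim\frac1N\int f_N\,d\mu$. This supremum is zero by Theorem~\ref{t:FM}. So the curve $P\phi_tc$ has length at most $e^{o(t)}$ as $t\to\infty$, while its distance from $o$ is at least $t-O(1)$. By (H4), the segment joining its ends leaves every compact set. By (H3), $c(0)^+=c(1)^+$. Two vectors of an unstable leaf with the same forward endpoint lie in the same fiber, and the argument applies to every subarc.

\smallskip
\emph{Step 2. There is a fiber on which $G^\st\ne G^\un$ everywhere.}
The set $\mathcal H:=\{G^\st=G^\un\}\subset T_1M$ is compact and invariant. For invariant measures on $\mathcal H$, Theorem~\ref{t:FM} gives $E^\un\subset G^\st\subset E^\st\oplus E^{\rm c}$, that is, $E^\un=0$. By Ruelle's inequality and the variational principle, $\mathcal H$ has zero entropy, and so has $\chi(\mathcal H)$. But $h(\psi_1)=h(\phi_1)$ is the volume growth rate of $\tM$ \cite{FM}, which is positive because the non-elementary hyperbolic group $\Gamma$ grows exponentially. Hence $\chi(\mathcal H)\ne X$.

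\smallskip
\emph{Step 3. Conclusion.}
Let $\cI(\theta)$ be a fiber as in Step 2. The leaf $\cF^\un(\theta)$ is a $C^1$ surface whose product with $\bR$ is homeomorphic to $\tM$, so it is a plane. A cell-like subset of the plane is a non-separating continuum, and thus has arbitrarily small neighborhoods which are open discs. On a small such disc around $\cI(\theta)$, the intersection $G^\st\cap G^\un$ is a continuous tangent line field. It is spanned by a continuous unit vector field.

By Peano's theorem this field has a maximal integral curve through $\theta$. By Step 1 the curve stays in the compact set $\cI(\theta)$, so it is defined for all time. By the Poincar\'e--Bendixson theory for continuous vector fields \cite[Chapter VII, Sections 3--4]{Har}, a field on an open disc with a relatively compact forward trajectory has a zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
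Case (i) is contained in Proposition~\ref{p:lift}. In case (ii), the forward orbit of $\nu$-almost every point accumulates on all of $X$, since $\nu$ is ergodic and has full support. So $\nu(X_0)=1$ by Proposition~\ref{p:ba}, and Proposition~\ref{p:lift} applies. Case (iii) reduces to case (i) by Proposition~\ref{p:rank}.
\end{proof}

\end{document}
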